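\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calG}{\mathcal G}
\newcommand{\calO}{\mathcal O}
\newcommand{\calY}{\mathcal Y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CT}{CT}

\title{Rational reductions and recursively enumerable sets}
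\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which sets occur as the set of places where a smooth projective variety has geometrically rational reduction. For varieties over $\Q(t)$, reduced modulo odd primes, we show that these are exactly the recursively enumerable sets. In odd characteristic, we show that every recursively enumerable union of closed subvarieties of affine space over $\F_p(\theta)$ is, after adjoining one transcendental, the exact rationality locus of a smooth projective family. We deduce that the primes at which a variety over $\Q$ becomes birational to the product of a fixed elliptic curve and a projective space can form any recursively enumerable set, up to finitely many exceptions. We also deduce that rationality is undecidable in every odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth projective variety in characteristic zero. At which primes does $Y$ become rational? Frei, Hassett and V\'arilly-Alvarado \cite{FHV} ask whether this set can be infinite, or of positive density, when $Y$ is geometrically irrational. They obtain positive density for certain conjecturally irrational cubic fourfolds. The rational reductions come from the vanishing of a Brauer class on a K3 surface, which can be read off from Frobenius acting on cohomology. Similarly, in the complex families of Hassett, Pirutka and Tschinkel \cite{HPT}, rational fibers appear along Noether--Lefschetz loci.

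One might hope that the set of rational fibers always has a description of this kind. There is one obvious constraint: a rational variety can be recognized by searching for a parametrization, so the set is recursively enumerable. We show that, once the equations may contain a transcendental constant, there is no other constraint on the set of odd primes.

To state this, define a \emph{$t$-family} over a scheme $B$ to be a smooth projective morphism $\calY\to U$ with geometrically connected fibers, where $U\subset B\times\A^1_t$ is open and surjects onto $B$. Each point $b\in B$ then gives a smooth projective variety $Y_b$ over $\kappa(b)(t)$.

\subsection{Reduction modulo primes}
A $t$-family over $\Spec\Z[1/2]$ gives a variety $Y_0$ over $\Q(t)$ with a good reduction $Y_p$ over $\F_p(t)$ for every odd prime $p$.

\begin{theorem}\label{thm:primes}
For a set $S$ of odd primes, the following are equivalent:
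\begin{enumerate}
\item $S$ is recursively enumerable;
\item there is a $t$-family over $\Spec\Z[1/2]$ such that $Y_p$ is geometrically rational exactly when $p\in S$.
\end{enumerate}
The family can be chosen so that $Y_0$, and each $Y_p$ with $p\notin S$, is not geometrically stably rational, and so that its relative dimension is bounded independently of $S$.
\end{theorem}

\begin{example}
The primes of rational reduction can be exactly the twin primes, or exactly the Mersenne primes. They can be the primes with leading decimal digit $1$, which have no natural density. They can also form a set for which membership is undecidable.
\end{example}

Ambrosi and Valloni \cite{AV}, building on \cite{HPT}, construct stably irrational varieties with rational reduction at a given large prime. Frei and Ji \cite{FJ} study the failure of a local-to-global principle for rationality over the ground field, using a geometrically rational threefold. Theorem~\ref{thm:primes} differs from these results, and from \cite{FHV}, in deciding geometric rationality at every odd prime according to a prescribed pattern.

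\subsection{Families in positive characteristic}
For a fixed characteristic we can treat bases of any dimension. A subset of affine space is a \emph{recursively enumerable union of closed subsets} if it equals $\bigcup_n Z_n$, where an algorithm lists equations for the closed subsets $Z_n$.

\begin{theorem}\label{thm:loci}
Let $p$ be an odd prime, let $B=\A^s_{\F_p(\theta)}$, and let $\Sigma\subset B$ be a recursively enumerable union of closed subsets. There is a $t$-family over $B$ with the following property. For every point $b\in B$, closed or not, $Y_b$ is geometrically rational if $b\in\Sigma$, and is not geometrically stably rational if $b\notin\Sigma$.
\end{theorem}

For instance, with $s=1$, the fiber $Y_b$ can be geometrically rational exactly when $b\in\F_p(\theta)$, or exactly when $b$ is an irreducible polynomial in $\F_p[\theta]$.

\begin{remark}
The existence of a birational parametrization of bounded degree is a computable constructible condition; compare \cite{dFF}. Every rationality locus is therefore a recursively enumerable union of locally closed subsets. In characteristic zero, rationality loci of smooth projective families are also stable under specialization \cite{KT}. Theorem~\ref{thm:loci} realizes every subset satisfying these two constraints.
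\end{remark}

\begin{remark}
Our proof of irrationality uses the degeneration $t\to0$. It does not decide rationality of the fibers with $p\notin S$ after $t$ is specialized to $\Fbar_p$. Thus we do not determine the possible sets of rational reduction for varieties over number fields. We also do not prove an analogue of Theorem~\ref{thm:loci} in characteristic zero.
\end{remark}

\subsection{Application: varieties over $\Q$}
Taking $t$ to be a function on the elliptic curve $E\colon y^2=x^3-x$ gives a statement about reductions over finite fields.

\begin{cor}\label{cor:Q}
For every recursively enumerable set $S$ of primes, there is a smooth projective variety $X$ over $\Q$ such that, for all but finitely many $p$, the reduction $X_p$ is geometrically birational to $E\times\PP^{\dim X-1}$ if and only if $p\in S$.
\end{cor}

\subsection{Application: decidability}

\begin{cor}\label{cor:undec}
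Fix an odd prime $p$. No algorithm decides whether a smooth projective variety over $\F_p(t)$ is geometrically rational. The same holds for geometric stable rationality.
\end{cor}

\subsection{Outline of the paper}
In \S\ref{s:ingredients} we introduce Diophantine conditions whose unknowns range over projective varieties. In \S\ref{s:prelims} we convert any such condition into a rationality problem, in all characteristics different from $2$ at once. The obstruction is a variant of Koll\'ar's use of anisotropic special fibers to separate $R$-equivalence classes \cite{Kol}. Theorems~\ref{thm:primes} and~\ref{thm:loci} are proved in \S\ref{s:primes} and \S\ref{s:loci}, and the applications in \S\ref{s:applications}.

Several ideas come from work on Hilbert's tenth problem. Kim and Roush \cite{KR} combined elliptic curves with Tsen's theorem over function fields in two variables, and Eisentr\"ager \cite{Eis} extended their method to positive characteristic. Recovering an endomorphism ring from algebraic dependence appears in work of Evans and Hrushovski \cite{EH}. Lemma~\ref{lem:integers} is a uniform version of an argument of Denef \cite{Den}. Pheidas \cite{Phe} detected powers of Frobenius using Artin--Schreier equations, and Pasten \cite{Pas} did so using square classes. The additional difficulties here are that \S\ref{s:primes} must be uniform in $p$, and that unwanted solutions can never be removed by an inequation.

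\subsection*{Notation}
Throughout, $R$ is $\Z[1/2]$ or $\F_p(\theta)[b_1,\dots,b_s]$ with $p$ odd, and $B=\Spec R$. Given $b\in B$, we write $k$ for an algebraic closure of $\kappa(b)$, and
\[
L=k(E\times E)=k(x_1,y_1,x_2,y_2),\qquad P_i=(x_i,y_i)\in E(L).
\]
The ring $\calA=R[x_1,y_1,x_2,y_2]/(y_i^2-x_i^3+x_i)_{i=1,2}$ maps to $L$ for every $b$. In characteristic $p$ we put $\wp(w)=w^p-w$.

\section{Ingredients for the proofs}\label{s:ingredients}

\subsection{Recursively enumerable sets}

\begin{theorem}[Davis--Putnam--Robinson--Matiyasevich; see \cite{Mat}]\label{thm:DPRM}
There is an integer polynomial $\Phi(\sigma,n,m_1,\dots,m_l)$ such that every recursively enumerable set of positive integers equals
\[
\{n\in\Z:\Phi(\sigma,n,m)=0\text{ for some }m\in\Z^l\}
\]
for some $\sigma\in\Z$. One can compute $\sigma$ from an algorithm listing the set.
\end{theorem}

\begin{theorem}[Demeyer \cite{Dem}]\label{thm:Demeyer}
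Every recursively enumerable subset of $\F_p[\theta]^n$ is the projection of the set of solutions in $\F_p[\theta]$ of a polynomial equation with coefficients in $\F_p[\theta]$.
\end{theorem}

\subsection{Projectively Diophantine conditions}

\begin{defn}
Let $V$ be a projective $R$-scheme. A collection of subsets $D_b\subset V(L)$, one for each $b\in B$, is \emph{projectively Diophantine} if there is a projective morphism $W\to V_\calA$ such that $D_b$ is the image of $W(L)$ for every $b$. In particular, a subset $\Sigma\subset B$ is projectively Diophantine if there is a projective $\calA$-scheme $W$ with
\[
W(L)\neq\emptyset\iff b\in\Sigma.
\]
\end{defn}

These collections are closed under finite products, finite intersections and projections. We identify $L$ with $\PP^1(L)\setminus\{\infty\}$. Suppose some unknowns in $\PP^1(L)$ are already forced to be finite. We may then impose any further projective condition whose coefficients are polynomials in them, because a projective scheme over $\A^n$ extends to one over $(\PP^1)^n$. In particular, we may adjoin their sums, products, and quotients with nonzero denominator as new unknowns. We may also require that they be squares, or lie in $\wp(L)$.

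\subsection{Conics and cyclic algebras}
We use Tsen's theorem, and Springer's theorem that an anisotropic quadratic form stays anisotropic over extensions of odd degree.

Let $F$ be a field of characteristic $p$, with $\alpha\in F$ and $\beta\in F^\times$. The class $[\alpha,\beta)\in\Br(F)[p]$ vanishes if and only if $\beta$ is a norm from $F[\vartheta]/(\vartheta^p-\vartheta-\alpha)$. It is additive in $\alpha$ and multiplicative in $\beta$. It vanishes if $\alpha\in\wp(F)$ or $\alpha=\beta$ \cite[XIV, \S5]{Ser}.

\section{Preliminaries}\label{s:prelims}

\begin{prop}\label{prop:convert}
Let $\Sigma\subset B$ be projectively Diophantine. There is a $t$-family over $B$ such that $Y_b$ is rational over $k(t)$ for $b\in\Sigma$, and is not geometrically stably rational for $b\notin\Sigma$.
\end{prop}

The proof occupies this section.

\begin{lemma}\label{lem:quadrics}
There are quadratic forms $q_1,\dots,q_r$ over $R[x_1,x_2]$, in variables $w=(w_1,\dots,w_N)$, with the following properties for every $b\in B$.
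\begin{enumerate}
\item If $b\in\Sigma$, they have a common nontrivial zero over $k(x_1,x_2)$.
\item If they have a common nontrivial zero over $L$, then $b\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a Veronese embedding, the field-valued points of $W$ are cut out by quadratic forms over $\calA$. Substitute $w'+y_1w''+y_2w'''+y_1y_2w''''$ for the vector of variables, and let the $q_i$ be the coefficients of $1,y_1,y_2,y_1y_2$ in the resulting equations. This gives (1).

Suppose the $q_i$ have a nontrivial zero over $L$. Form the vector $w'+y_1w''+y_2w'''+y_1y_2w''''$ with each of the four choices of signs for $y_1,y_2$. Each vector solves the corresponding conjugate of the original equations, and at least one is nonzero. Applying an automorphism of $L/k(x_1,x_2)$ gives a point of $W(L)$.
\end{proof}

Put $c=r+1$. Choose $e\geq1$ with
\begin{equation}\label{eq:e}
2^e-c+1>e+2+cN,
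\end{equation}
and put $n=e+2$. Let $\A^{n+1}\subset\PP^{n+1}$ have coordinates $x_0,\dots,x_n$. With $y_i^2=x_i^3-x_i$, define
\[
g=\prod_{\pm}(x_0\pm y_1\pm\dots\pm y_n)\in\Z[x_0,\dots,x_n].
\]
The $2^n$ conjugates of $y_1+\dots+y_n$ over $k(x_1,\dots,x_n)$ are distinct. Hence $\{g=0\}$ is integral over $k$, with function field $L'=k(E^n)$.

For $j\in J=\{0,1\}^e$, put $\epsilon^j=\prod_\nu\epsilon_\nu^{j_\nu}$, where $\epsilon_\nu=x_{\nu+2}^2+1$. Fix a subset $J_0\subset J$ with $c$ elements. Let $\PP^M$ have as coordinates a variable $u_j$ for each $j\in J$ and a copy $w^{(j)}$ of $w$ for each $j\in J_0$. Define
\[
A_0=\sum_{j\in J}\epsilon^ju_j^2,\qquad
A_i=\sum_{j\in J_0}\epsilon^jq_i(w^{(j)})\quad(1\le i\le r).
\]

\begin{lemma}\label{lem:aniso}
If $A_0,\dots,A_r$ have a common nontrivial zero over $L'$, then $b\in\Sigma$.
\end{lemma}

\begin{proof}
The function $x^2+1$ has a simple zero on $E_k$, so $L'$ embeds over $L$ in $L((\epsilon_1))\cdots((\epsilon_e))$. Under the valuation with value group $\Z^e$ and residue field $L$, the $\epsilon^j$ have distinct values modulo $2\Z^e$. Thus $A_0=0$ forces $u=0$.

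For each nonzero $w^{(j)}$, let $\omega_j$ be a coordinate of least value. A unique $j$ minimizes the value of $\epsilon^j\omega_j^2$. Dividing the equations by this element and reducing gives a nontrivial zero of all the $q_i$ over $L$. Apply Lemma~\ref{lem:quadrics}.
\end{proof}

Homogenize the $gA_i$ to a common bidegree $(d,2)$ on $\PP^{n+1}\times\PP^M$. Our varieties are defined by
\begin{equation}\label{eq:Y}
f_i=gA_i+C_i=0\qquad(0\le i\le r),
\end{equation}
where the $C_i$ are forms of bidegree $(d,2)$ in the ideal generated by the $u_j$.

\begin{lemma}\label{lem:smooth}
The $C_i$ can be chosen with coefficients in $t\Z[t]$ so that, over $k(t)$ and for every $b\in B$:
\begin{enumerate}
\item the differentials of the $f_i$ are independent at every point of \eqref{eq:Y};
\item the matrix $(\partial f_i/\partial u_j)$ has rank $c$ at every point of $\Pi=\{u=0\}$.
\end{enumerate}
\end{lemma}

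\begin{proof}
First take general $C_i$ over $k$. At a point outside $\Pi$, their $1$-jets can be prescribed freely. The usual dimension count therefore gives (1) outside $\Pi$. At a point of $\Pi$, the $c\times 2^e$ matrix in (2) can be prescribed freely, and it drops rank in codimension $2^e-c+1$. Since $\dim\Pi=e+2+cN$, inequality \eqref{eq:e} gives (2), and hence (1) along $\Pi$.

Let $a_1,\dots,a_m$ be the coefficients of the $C_i$. By properness, the locus in $B\times\A^m$ where (1) or (2) fails is closed. Choose finitely many equations for it in $R[a_1,\dots,a_m]$. For each $b$, one of them is nonzero over $\kappa(b)$. Let $D\ge2$ exceed all their degrees, and set $a_\nu=t^{D^\nu}$. This substitution sends distinct monomials in these equations to distinct powers of $t$, so a nonzero equation stays nonzero.
\end{proof}

Fix this choice. A positive-dimensional complete intersection of ample divisors in $\PP^{n+1}\times\PP^M$ is geometrically connected. Thus \eqref{eq:Y} defines a $t$-family.

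\begin{lemma}\label{lem:rational}
If $b\in\Sigma$, then $Y_b$ is rational over $k(t)$.
\end{lemma}

\begin{proof}
Let $w^\circ$ be a nontrivial zero of the $q_i$ over $k(x_1,x_2)$. The generic fiber $V\subset\PP^M$ of $(Y_b)_{k(t)}\to\PP^{n+1}$ contains the linear space
\[
\Lambda=\{u=0,\ w^{(j)}=\lambda_jw^\circ\}\simeq\PP^{c-1}.
\]
In particular $V$ is nonempty, hence integral. Choose coordinates $(\lambda,v)$ on $\PP^M$ with $\Lambda=\{v=0\}$. Then
\[
f_i=\sum_j\ell_{ij}(v)\lambda_j+Q_i(v),
\]
where $\ell(v)$ is a $c\times c$ matrix of linear forms.

We claim that $\det\ell\neq0$. Otherwise, choose a geometric point $v$ where $\ell$ has its maximal rank, and nonzero vectors $\mu,\lambda$ with $\mu\ell(v)=0=\ell(v)\lambda$. Then $\mu\ell(v')\lambda=0$ for every $v'$, since otherwise a general combination of $\ell(v)$ and $\ell(v')$ would have larger rank. Thus $\sum\mu_if_i$ is singular at $(\lambda,0)\in\Lambda$, contradicting Lemma~\ref{lem:smooth}(2).

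Where $\det\ell(v)\ne0$, the equations determine $\lambda$ uniquely. Projection from $\Lambda$ is therefore a birational map $V\dashrightarrow\PP^{M-c}$.
\end{proof}

For the converse, we follow a rational curve as it leaves the hypersurface $\{g=0\}$. This hypersurface is birational to an abelian variety, so its generic point cannot move along a rational curve inside it. This forces the curve through a region where $gA_i$ dominates $C_i$.

\begin{lemma}\label{lem:irrational}
If $Y_b$ is geometrically stably rational, then $b\in\Sigma$.
\end{lemma}

\begin{proof}
The variety $Y=Y_b$ is stably rational over some finite extension $K=k((\varpi))$ of $k((t))$. Hence there is a dense open $Y^\circ\subset Y_K$, lying over $\A^{n+1}$, whose inclusion in $Y_K$ factors through an open subset of an affine space. It has a $K$-point $P'$. Over any extension of $K$, any two points of $Y^\circ$ are joined by a rational curve in $Y$, namely the image of a line.

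Put $\Omega=L'((\varpi))$, with valuation $v$. Let $\eta\in\A^{n+1}(L')$ be the generic point of $\{g=0\}$. Every point of $\Pi$ above $\eta$ lies on $Y$. Since $Y_\Omega$ is smooth and integral, the implicit function theorem gives a nearby point $P\in Y^\circ(\Omega)$ whose image in $\A^{n+1}$ is congruent to $\eta$ modulo $\varpi t$.

Choose $\phi\colon\PP^1_\Omega\to Y_\Omega$ with $\phi(0)=P$ and $\phi(\infty)=P'$. Write $\beta=(\beta_0,\dots,\beta_n)\in\Omega(\tau)^{n+1}$ for its projection to $\A^{n+1}$.

For $\rho\in\R$, let $v_\rho$ be the valuation on $\Omega(\tau)$ given by
\[
v_\rho\Bigl(\sum a_i\tau^i\Bigr)=\min_i\,(v(a_i)+i\rho).
\]
For $h\neq0$, the function $\rho\mapsto v_\rho(h)$ is continuous and piecewise linear, with integral slopes and intercepts. Put
\[
\delta(\rho)=\min_i v_\rho(\beta_i-\eta_i).
\]
For $\rho\gg0$, the choice of $P$ gives $\delta(\rho)>0$ and $v_\rho(g(\beta))>v(t)$. For $\rho\ll0$ we have $\delta(\rho)\le0$, since $\beta_1(\infty)\in K$ while $\eta_1\in L'\setminus k$. Let $\rho_0$ be the largest zero of $\delta$. It is rational, say $\rho_0=m/l$ in lowest terms with $l>0$.

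The residue field of $v_{\rho_0}$ is $L'(\bar\tau)$, where $\bar\tau$ is the class of $\tau^l/\varpi^m$. Since $\delta(\rho_0)=0$, the reduction $\bar\beta\in L'(\bar\tau)^{n+1}$ exists and differs from $\eta$. Since $\delta(\rho)>0$ for $\rho>\rho_0$, each $\bar\beta_i-\eta_i$ vanishes at $\bar\tau=0$. So $\bar\beta$ is a nonconstant rational curve through $\eta$. It cannot lie in $\{g=0\}$, which near $\eta$ is isomorphic to an open subset of $E^n$. Hence $v_{\rho_0}(g(\beta))=0$.

By continuity, there is an irrational $\rho>\rho_0$ with
\[
0<v_\rho(g(\beta))<v(t).
\]
The residue field of $v_\rho$ is $L'$, and $\beta$ reduces to $\eta$. Scale the $\PP^M$-coordinates of $\phi$ to have minimal value $0$, divide \eqref{eq:Y} by $g(\beta)$, and reduce. The terms $C_i/g$ disappear, since $t$ divides $C_i$. We obtain a nontrivial zero of $A_0,\dots,A_r$ over $L'$, and Lemma~\ref{lem:aniso} applies.
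\end{proof}

This proves Proposition~\ref{prop:convert}. \qed

\section{Proof of Theorem~\ref{thm:primes}}\label{s:primes}

The lemmas in this section hold for either choice of $R$. Put $\calO=\End(E_k)$. Every point of $E(L)$ is a morphism $E^2\to E$, so it has the form $aP_1+a'P_2+Q$ with $a,a'\in\calO$ and $Q\in E(k)$. Write $A\sim A'$ if the morphism $(A,A')\colon E^2\to E^2$ is not surjective.

\begin{lemma}\label{lem:dependence}
The relation $\sim$ is projectively Diophantine.
\end{lemma}

\begin{proof}
Write $y(A)=a_1/a_0$ and $y(A')=a_1'/a_0'$ in $\PP^1(L)$. We show that $A\sim A'$ if and only if the conic
\[
a_0a_0'X^2=a_1a_0'Y^2+a_0a_1'Z^2
\]
has an $L$-point. If the conic is degenerate, then $A$ or $A'$ is constant and both conditions hold. Assume it is nondegenerate.

If $A\sim A'$, the conic is defined over a field of transcendence degree at most one over $k$. It has a point by Tsen's theorem.

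Otherwise, $(A,A')$ is a translate of an isogeny, so it factors as a purely inseparable map followed by a finite \'etale map. The function $y$ is a uniformizer at $(0,0)\in E$. The function field of the \'etale cover therefore embeds in $k((y(A)))((y(A')))$, where the conic has no point. The purely inseparable map has odd degree, so the conic has no $L$-point by Springer's theorem.
\end{proof}

Say that $A\in E(L)$ \emph{represents} $a\in\calO$ if $A-aP_1$ is constant.

\begin{lemma}\label{lem:ring}
For any finite system of polynomial equations with integer coefficients in noncommuting variables, the tuples representing its solutions in $\calO$ form a projectively Diophantine collection.
\end{lemma}

\begin{proof}
A point $A$ represents some $a$ exactly when $A\sim P_1$. In that case, the conditions
\[
A^*\sim P_2,\qquad A+A^*\sim P_1+P_2
\]
say that $A^*-aP_2$ is constant. Suppose $A_i$ represents $a_i$ for $i=1,2,3$, and choose $A_i^*$ in this way. The point $P_1$ represents $1$, the points $A_1\pm A_2$ represent $a_1\pm a_2$, and
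\[
a_1=0\iff A_1\sim P_2,\qquad
a_3=a_1a_2\iff P_1+A_2^*\sim A_1+A_3^*.
\]
For the last equivalence, subtract $a_1$ times the first point from the second. Up to a constant, this leaves $(a_3-a_1a_2)P_2$.
\end{proof}

\begin{lemma}\label{lem:insep}
Suppose $A$ represents $a\neq0$ and $y(A)/y_1$ is a square in $L$. Then $a$ has separable degree one. In characteristic $p$, the hypothesis holds for $A=\pi^mP_1$, where $\pi$ is the $p$-power Frobenius and $m\ge0$.
\end{lemma}

\begin{proof}
The function $y$ has odd order at exactly four points of $E$. The inseparable degree of $a$ is odd, so $y(A)$ has odd order along exactly $4\deg_s(a)$ divisors of $E^2$. This gives the first assertion. The second follows from $y(\pi^mP_1)=y_1^{p^m}$.
\end{proof}

The ring $\calO$ varies with $p$. However, each of its commutative subrings embeds in the ring of integers of an imaginary quadratic field. We treat all such rings at once.

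\begin{lemma}\label{lem:integers}
Let $\calO'$ be a subring of the ring of integers of an imaginary quadratic field. Each of the conditions $\xi\neq0$ and $\xi\in\Z$ on $\xi\in\calO'$ is equivalent to the solvability in $\calO'$ of a polynomial system with integer coefficients and parameter $\xi$. The systems do not depend on $\calO'$.
\end{lemma}

\begin{proof}
For the first condition, use $\xi\xi'=(2\zeta-1)(3\zeta-1)$. The right side never vanishes. Conversely, a nonzero $\xi$ divides a nonzero integer, and the Chinese remainder theorem supplies $\zeta\in\Z$.

For the second, suppose $u^2-2v^2=1$, and write
\[
(u+v\sqrt2)^{120}=U+V\sqrt2,
\]
with $U,V$ integer polynomials in $u,v$. The element $u+v\sqrt2$ is a unit in a quartic CM field. Its ratio with its complex conjugate is thus a root of unity, of order dividing $120$. Hence $U,V\in\Z$. Let $V'$ come from a second solution $(u',v')$, put $\nu=2\xi+1$, and impose
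\[
V\neq0,\qquad 3\nu\mid V,\qquad V^2\mid V'-\nu V.
\]
The last condition and its conjugate show that $(\nu-\bar\nu)/V$ is an algebraic integer. Since $|\nu-\bar\nu|\le2|\nu|<|V|$, it is zero. So $\xi\in\Z$.

Conversely, let $\xi\in\Z$. Take $u+v\sqrt2$ to be a positive power of $3+2\sqrt2$ congruent to $1$ modulo $3\nu$, and take $u'+v'\sqrt2$ to be its $\nu$th power. As $\nu$ is odd and $U^2\equiv1\pmod{V^2}$, we have $V'\equiv\nu U^{|\nu|-1}V\equiv\nu V\pmod{V^3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Assume (2). The fields $\overline{\F_p(t)}$ are computable, uniformly in $p$. Searching over all $p$ for mutually inverse rational maps between $Y_p$ and projective space lists $S$.

Assume (1), take $R=\Z[1/2]$, and choose $\sigma$ for $S$ by Theorem~\ref{thm:DPRM}. Consider the following conditions on elements $n,m_1,\dots,m_l,a,a'$ of $\calO$:
\[
n,m_1,\dots,m_l\in\Z,\qquad \Phi(\sigma,n,m)=0,\qquad n=aa',\qquad a^{12}\neq1.
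\]
Express them as equations by Lemma~\ref{lem:integers}, and require all unknowns, including the auxiliary ones, to commute. Require also that $y(A)/y_1$ be a square, where $A$ is the point representing $a$. By Lemma~\ref{lem:ring}, the set $\Sigma\subset B$ where this system has a solution is projectively Diophantine.

If $p\in S$, take $n=p$, $A=\pi P_1$, and $a'$ the dual of $\pi$. All remaining unknowns can be chosen in $\Z[\pi]$, so $p\in\Sigma$.

Conversely, suppose there is a solution at $b$. Then $n\in S$, so $a\neq0$. The isogeny $a$ has separable degree one by Lemma~\ref{lem:insep}. It is not an automorphism, since $a^{12}\neq1$. Hence $k$ has characteristic $p>0$, and $p$ divides $\deg a$, which divides $n^2$. As $n$ is prime, $p=n\in S$.

Thus $\Sigma=S$, and in particular $\Sigma$ omits the generic point. Proposition~\ref{prop:convert} gives the required family.

Finally, $S$ enters the system only through $\sigma$, which we may represent by the section $\sigma P_1\in\PP^2(\calA)$. This section is cut out by three linear forms, since the linear forms vanishing on it form a direct summand of $\calA^3$. So the numbers $N$ and $r$ of Lemma~\ref{lem:quadrics} are bounded independently of $S$, and hence so is the dimension.
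\end{proof}

\section{Proof of Theorem~\ref{thm:loci}}\label{s:loci}

Now $R=\F_p(\theta)[b_1,\dots,b_s]$. Write $x=x_1$ and $z=x_2$. The letters $q,q',Q,r,M$ now denote powers of $p$. Our aim is to evaluate an arbitrary polynomial at $b$ using a bounded number of unknowns. We obtain the value as the constant term of a Laurent polynomial in $x$, and we detect that constant term with a Brauer class.

\subsection{Powers of Frobenius}

\begin{lemma}\label{lem:frob}
The set of triples $(x^q,x^{q'},x^{qq'})$ is projectively Diophantine.
\end{lemma}

\begin{proof}
Let $A$ represent $a\neq0$. This condition is projectively Diophantine by Lemmas~\ref{lem:ring} and~\ref{lem:integers}, again with commuting unknowns. Require that $y(A)/y_1$ be a square and that
\[
x(A)-x\in\wp(L),\qquad x(A)^{-1}-x^{-1}\in\wp(L).
\]
These conditions hold for $A=\pm\pi^mP_1$.

Conversely, Lemma~\ref{lem:insep} gives $x(A)=h^q$, with $h\in k(x_1,y_1)$ of degree two on $E$. Then $h-x$ and $h^{-1}-x^{-1}$ lie in $\wp(L)$. Their poles have order at most $2$, whereas poles of elements of $\wp(L)$ have order divisible by $p$. Both functions are therefore constant, which forces $h=x$. Thus $A=\pm\pi^mP_1$ with $q=p^m$.

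Now take three such points and impose $a_3=a_1a_2$ by Lemma~\ref{lem:ring}.
\end{proof}

\begin{lemma}\label{lem:constants}
\leavevmode
\begin{enumerate}
\item The subset $\PP^1(k)\subset\PP^1(L)$ is projectively Diophantine.
\item Let $\beta=\beta_1/\beta_0$ and $\beta'=\beta'_1/\beta'_0$ be points of $\PP^1(k)$, with coordinates in $k$. Then $(\beta_0x-\beta_1)(\beta_0'x^q-\beta_1')$ is a square in $L$ if and only if $\beta'=\beta^q$.
\item The set of triples $(x^q,\beta,\beta^q)$ with $\beta\in\PP^1(k)$ is projectively Diophantine.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\to\PP^1$ be a hyperelliptic curve of genus two over $\F_p$. Then $C(L)=C(k)$, and its image is $\PP^1(k)$. This gives (1).

Modulo squares, the product in (2) is a product of linear forms vanishing at $\beta$ and $\beta'^{1/q}$. If these points differ, its square root generates a quadratic extension of $k(x)$ with two branch points. The algebraic closure of $k(x)$ in $L$ is $k(E)$, a quadratic extension with four branch points. This gives (2).

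For (3), write $\beta_i=\gamma_i^2$ and $\beta_i'=\gamma_i'^2$ with $\gamma,\gamma'\in\PP^1(k)$. The product in (2) then has bidegree $(2,2)$, so its square root defines a double cover of $\PP^1\times\PP^1$. We require that $(\gamma,\gamma')$ lift to an $L$-point of this cover.
\end{proof}

By symmetry, both lemmas also hold with $z$ in place of $x$.

\subsection{Constant terms}
Write $\CT(F)$ for the constant term of $F\in k[x,x^{-1}]$.

\begin{prop}\label{prop:CT}
There is a projectively Diophantine relation between $F,c\in\PP^1(L)$ which, whenever $F\in k[x,x^{-1}]$, holds if and only if $c=\CT(F)$.
\end{prop}

\begin{proof}
Introduce as unknowns $z^Q$ and a constant $e=e_1/e_0\in\PP^1(k)$, and require $c=e^{pQ}$. Let $N_e(X_0,\dots,X_{p-1})$ be the norm of $\sum X_i\vartheta^i$ in the algebra
\[
L[\vartheta]/(\vartheta^p-e_0^{p-1}\vartheta-e_0^pz^QF+e_1^pz).
\]
Require a nontrivial solution of
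\begin{equation}\label{eq:norm}
N_e(X_0,\dots,X_{p-1})=xY^p.
\end{equation}
This equation is invariant under $(e_0,e_1,X_i,Y)\mapsto(\lambda e_0,\lambda e_1,\lambda^{-i}X_i,Y)$. It therefore defines a closed subscheme of a projective bundle over $\PP^1$, and the relation is projectively Diophantine.

If $e=\infty$, then \eqref{eq:norm} reads $\sum(-z)^iX_i^p=xY^p$. This has no nontrivial solution, because $x,z$ is a $p$-basis of $L$. If $e$ is finite, then \eqref{eq:norm} has a nontrivial solution exactly when
\[
\xi=[z^QF-e^pz,\,x)
\]
vanishes in $\Br(L)$. Indeed, a solution with $Y=0$ forces the Artin--Schreier algebra to split. Since $[L:k(x,z)]=4$ is prime to $p$, we may test the vanishing of $\xi$ over $k(x,z)$.

Let $j=p^aj'$ be a nonzero integer with $p\nmid j'$. In any field containing $k(x)$, and for any $\gamma\ne0$, we have
\begin{equation}\label{eq:monomial}
j'\,[\gamma^{p^{a+1}}x^j,\,x)=j'\,[\gamma^px^{j'},\,x)=[\gamma^px^{j'},\,\gamma^px^{j'})=0.
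\end{equation}
Put $\lambda=\CT(F)^{1/Q}-e^p$. The constant term of $z^QF-e^pz$ with respect to $x$ is congruent to $\lambda z$ modulo $\wp(k(z))$.

Suppose $Q>|j|$ for all monomials $x^j$ of $F$. Then \eqref{eq:monomial} removes every nonconstant monomial, so $\xi=[\lambda z,x)$ over $k(x,z)$. Choosing $e$ with $\lambda=0$ shows that the relation holds for $c=\CT(F)$.

Conversely, suppose $\xi=0$ for some $Q$ and $e$. Let $\kappa$ be the perfect closure of $k(z)$. Over $\kappa(x)$, equation \eqref{eq:monomial} gives $\xi=[\lambda z,x)$ with no condition on $Q$. If $\lambda\ne0$, the equation $\wp(w)=\lambda z$ defines a field extension of $\kappa$ of degree $p$. Norms from the resulting constant extension of $\kappa(x)$ have $x$-adic valuation divisible by $p$, so $x$ is not a norm. Thus $\lambda=0$, and $c=\CT(F)$.
\end{proof}

\subsection{Prescribing coefficients}

\begin{prop}\label{prop:words}
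There is a projectively Diophantine set $\calG\subset\Fbar_p[x,x^{-1}]$ with the following property. For any $M$ and any $g_0,\dots,g_{M-1}\in\F_p$, some $G\in\calG$ has coefficient $g_i$ at $x^{-i}$ for all $0\le i<M$.
\end{prop}

\begin{proof}
Consider the equation
\[
(a_0x-a_1)H^2=a_0x^Q-a_1
\]
in the unknowns $x^Q$, $a=a_1/a_0\in\PP^1(k)$ and $H\in\PP^1(L)$. By Lemma~\ref{lem:constants}(2), its solutions are $H=\pm(x-a)^{(Q-1)/2}$ with $a\in\F_Q$, and $H=\pm1$ with $a=\infty$. Let $\calG$ be the set of all
\[
G=x^M(H_1+\dots+H_p)\,\frac{1-x^{Q-rQ}}{1-x^{1-r}},
\]
where $M,Q,r/p$ are powers of $p$, and $H_1,\dots,H_p$ are solutions for the same $Q$. By Lemmas~\ref{lem:frob} and~\ref{lem:constants}, this is a projectively Diophantine subset of $\Fbar_p[x,x^{-1}]$.

Given $M$, choose $r=p^f>4M^2$. The integers $jp^i$, for $M\le j<2M$ and $0\le i<f$, are distinct modulo $r-1$. Indeed, a coincidence can be put in the form $jp^i\equiv j'$ with $0\le i\le f/2$. Both sides are less than $r-1$, so they are equal, and this forces $i=0$.

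By independence of characters of $\F_r^\times$, no nonzero polynomial $\sum_{M\le j<2M}\lambda_jX^j$ over $\F_r$ has trace zero at every point of $\F_r^\times$. By duality, the $\F_p$-linear map
\[
\F_p^{\,\F_r^\times}\longrightarrow\F_r^M,\qquad
(n_c)\longmapsto\Bigl(-\sum_c n_c\,c^{M+i}\Bigr)_{0\le i<M}
\]
is surjective. Choose $(n_c)$ mapping to $(g_i)$.

Every element of $\F_p$ is a sum of $p$ signs $\pm1$. Take $Q$ to be a sufficiently large power of $r$. By Weil's bound for quadratic character sums, every function $\F_r^\times\to\{\pm1\}$ has the form $c\mapsto(c-a)^{(Q-1)/2}$ for some $a\in\F_Q$. We can therefore choose the $H_\nu$ so that their sum $H=\sum_m h_mx^m$ satisfies $H(c)=n_c$ for all $c\in\F_r^\times$.

For $0\le i<M$, the coefficient of $x^{-i}$ in $G$ is then
\[
\sum_{l=0}^{Q-1}h_{l(r-1)-M-i}
=\sum_{m\equiv-M-i\ (\mathrm{mod}\ r-1)}h_m
=-\sum_{c\in\F_r^\times}H(c)\,c^{M+i}=g_i.
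\]
The first equality holds because $\deg H+2M<Q(r-1)$.
\end{proof}

\subsection{Evaluating polynomials}
For $G\in\calG$, let $g_i$ be its coefficient at $x^{-i}$, and define
\[
P_{G,q}(X_0,\dots,X_s)=\sum_{0\le i_0,\dots,i_s<q}g_{i_0+i_1q+\dots+i_sq^s}\,X_0^{i_0}\cdots X_s^{i_s}.
\]
For fixed $q$, these are polynomials over $\Fbar_p$ of degree less than $q$ in each variable. By Proposition~\ref{prop:words}, they include all such polynomials with coefficients in $\F_p$.

For $\beta=(\beta_0,\dots,\beta_s)\in k^{s+1}$, we have
\[
P_{G,q}(\beta)=\CT\Biggl(G\prod_{\nu=0}^s\frac{1-\beta_\nu^qx^{q^{\nu+1}}}{1-\beta_\nu x^{q^\nu}}\Biggr).
\]
Lemmas~\ref{lem:frob} and~\ref{lem:constants} and Proposition~\ref{prop:CT} now allow us to use $P_{G,q}(\beta)$ in projectively Diophantine conditions. The unknowns are $G$ and $x^q$, and the $\beta_\nu$ may be any constants already known to be finite.

\begin{proof}[Proof of Theorem~\ref{thm:loci}]
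The element $\theta\in k$ is transcendental over $\Fbar_p$. The set of values $P_{G,q}(\theta,0,\dots,0)$, subject to
\[
P_{G,q}(\theta,0,\dots,0)^p=P_{G,q}(\theta^p,0,\dots,0),
\]
is therefore exactly $\F_p[\theta]$. So this ring is projectively Diophantine. By Theorem~\ref{thm:Demeyer}, so is every recursively enumerable subset of $\F_p[\theta]^n$.

Write $\Sigma=\bigcup_n Z_n$, and put $\boldsymbol\theta_q=(\theta,\theta^q,\dots,\theta^{q^s})$. Call $(q,F_0,\dots,F_s)$ \emph{admissible} if the $F_i\in\F_p[X_0,\dots,X_s]$ have degree less than $q$ in each variable, and the common zero set of the $F_i(\theta,X_1,\dots,X_s)$ is one of the $Z_n$. Every $Z_n$ arises in this way, since a closed subset of $\A^s$ is cut out set-theoretically by $s+1$ equations. Equality of zero sets is decidable, so
\[
T=\{(\theta^q,F_0(\boldsymbol\theta_q),\dots,F_s(\boldsymbol\theta_q)):(q,F_0,\dots,F_s)\text{ admissible}\}
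\]
is a recursively enumerable subset of $\F_p[\theta]^{s+2}$.

Consider the following projectively Diophantine conditions on $x^q$ and $G_0,\dots,G_s\in\calG$:
\begin{gather}
(\theta^q,P_{G_0,q}(\boldsymbol\theta_q),\dots,P_{G_s,q}(\boldsymbol\theta_q))\in T,\label{eq:code}\\
P_{G_i,q}(\theta,b_1,\dots,b_s)=0\qquad(0\le i\le s).\label{eq:vanish}
\end{gather}
A polynomial over $\Fbar_p$ of degree less than $q$ in each variable is determined by its value at $\boldsymbol\theta_q$. Thus \eqref{eq:code} says exactly that $(q,P_{G_0,q},\dots,P_{G_s,q})$ is admissible, and every admissible tuple has this form. Hence \eqref{eq:code} and \eqref{eq:vanish} have a common solution if and only if $b$ lies in some $Z_n$.

So $\Sigma$ is projectively Diophantine, and Proposition~\ref{prop:convert} completes the proof.
\end{proof}

\section{Applications: varieties over $\Q$ and decidability}\label{s:applications}

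\begin{proof}[Proof of Corollary~\ref{cor:Q}]
Take the family constructed in \S\ref{s:primes} for $S\setminus\{2\}$, and pull it back along $t=x\colon E\to\PP^1$. Let $X$ be a smooth projective model over $\Q$ of the total space. For all but finitely many $p$, the geometric function field $K$ of $X_p$ is the function field of $Y_p$ over $\Fbar_p(E)$.

If $p\in S$, then $Y_p$ is rational over $\Fbar_p(t)$ by Proposition~\ref{prop:convert}. So $K$ is purely transcendental over $\Fbar_p(E)$.

Conversely, suppose $K\simeq\Fbar_p(E\times\PP^m)$. Any rational map $E\times\PP^m\dashrightarrow E$ factors through the first projection. Since our copy of $\Fbar_p(E)$ is algebraically closed in $K$, it coincides with the function field of the first factor. Hence $Y_p$ is geometrically rational, and $p\in S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undec}]
Given a Turing machine, let $S=\{p\}$ if it halts and $S=\emptyset$ otherwise. The integer $\sigma$ of Theorem~\ref{thm:DPRM} is computable from the machine, and so are the forms $gA_i$. We find a suitable $D$ by trying $D=2,3,\dots$ until the two conditions of Lemma~\ref{lem:smooth} hold over $\F_p(t)$.

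This computes equations for a smooth projective variety $Y_p$. By Lemmas~\ref{lem:rational} and~\ref{lem:irrational}, it is geometrically rational if the machine halts, and is not geometrically stably rational otherwise. An algorithm for either property would solve the halting problem.
\end{proof}

\end{document}
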